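\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\sg}{\sigma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Isolated Singularities of Fractional Semi-Linear Elliptic Equations beyond the Sobolev Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the isolated singularities of nonnegative solutions of $(-\Delta)^\sg u=u^p$ for every order $0<\sg<\frac n2$ and every exponent $\frac{n}{n-2\sg}<p<\frac{n-1+2\sg}{(n-1-2\sg)_+}$ other than $\frac{n+2\sg}{n-2\sg}$. Either the singularity is removable, or $u$ is asymptotically radial and comparable to $|x|^{-2\sg/(p-1)}$. No growth, energy or symmetry assumption is made. When $p$ is supercritical, or when $\sg\le2$, we also determine the exact limit. For $\sg=1$ this removes, in the range $\frac{n+2}{n-2}<p<\frac{n+1}{n-3}$, the a priori bound assumed by Bidaut-V\'eron and V\'eron (Invent. Math. 106: 489--539, 1991). The main tool is a reflection estimate that is uniform up to the singular point.
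\end{abstract}

\section{Introduction and Main results}
This paper is concerned with the behavior near the origin of nonnegative solutions of
\begin{equation}\label{eq}
(-\Delta)^\sg u=u^p\qquad\text{in } B_1\setminus\{0\},
\end{equation}
where $B_1$ is the unit ball of $\R^n$, $n\ge2$, $0<\sg<\frac n2$ and $p>\frac n{n-2\sg}$. The basic question is whether every solution with a non-removable singularity satisfies
\begin{equation}\label{two}
c_1|x|^{-\frac{2\sg}{p-1}}\le u(x)\le c_2|x|^{-\frac{2\sg}{p-1}}\qquad\text{near } x=0
\end{equation}
with positive constants $c_1,c_2$.

For $\sg=1$ the answer is yes if $p<\frac{n+2}{n-2}$, by Gidas--Spruck \cite{GS}, and if $p=\frac{n+2}{n-2}$, by Caffarelli--Gidas--Spruck \cite{CGS}. For $p>\frac{n+2}{n-2}$, Bidaut-V\'eron and V\'eron \cite{BV} described the solutions which are \emph{assumed} to satisfy the upper bound in \eqref{two}. They showed that the limiting profile is radial if $p<\frac{n+1}{n-3}$. The same assumption is made in the recent work of Xu--Yang \cite{XY} on an equation with drift. Non-radial profiles for larger $p$ were constructed by Dancer--Guo--Wei \cite{DGW}.

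For $0<\sg<1$, estimate \eqref{two} is due to Caffarelli--Jin--Sire--Xiong \cite{CJSX} when $p=\frac{n+2\sg}{n-2\sg}$, and to Yang--Zou \cite{YZ} when $p<\frac{n+2\sg}{n-2\sg}$. In the latter range Yang and Zou then found the exact limit and treated Hardy--H\'enon weights \cite{YZ2,YZ3}. Chen--Zhou \cite{CZ} reach supercritical exponents for a Dirichlet problem, under further assumptions involving the exterior datum. For subcritical equations of higher order, see Li \cite{Li} for upper bounds and asymptotic symmetry, and Yang \cite{Y} and Huang--Li--Yang \cite{HLY} for the classification when $\sg=2$. For critical equations, which we do not treat, see also \cite{JX,JLiaoX,K}.

Our aim is to go past the Sobolev exponent with no assumption on the solution, up to the Sobolev exponent of dimension $n-1$:
$$
p^*:=\frac{n-1+2\sg}{n-1-2\sg}\quad\text{if } n-1>2\sg,\qquad p^*:=\infty\quad\text{if } n-1\le2\sg .
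$$

For $0<\sg<1$ we use, as in \cite{YZ}, the extension of Caffarelli--Silvestre \cite{CS}. Write $X=(x,t)\in\R^n\times\R_+$, let $\B_R^+$ be the upper half-ball of radius $R$, and let $\partial^0\B_R^+=B_R$ be its flat boundary. The extension problem is
\begin{equation}\label{ext}
\begin{cases}
\operatorname{div}(t^{1-2\sg}\nabla U)=0&\text{in }\B_1^+,\\
\frac{\partial U}{\partial\nu^\sg}:=-\lim_{t\to0^+}t^{1-2\sg}\partial_tU=\kappa_\sg U^p&\text{on }\partial^0\B_1^+\setminus\{0\}.
\end{cases}
\end{equation}
The factor $\kappa_\sg=2^{1-2\sg}\Gamma(1-\sg)/\Gamma(\sg)$ can be removed by multiplying $U$ by a constant.

Let $K(x)=c_{n,\sg}|x|^{2\sg-n}$ be the fundamental solution of $(-\Delta)^\sg$. We call a function $0\le u\in C(B_1\setminus\{0\})$ a \emph{nonnegative solution} of \eqref{eq} in any one of the following situations.
\begin{itemize}
\item[(a)] $0<\sg<1$ and $u=U(\cdot,0)$, where $U\ge0$ is a weak solution of \eqref{ext} which lies in $W^{1,2}(t^{1-2\sg},\B_1^+\setminus\overline{\B_\epsilon^+})$ for all $\epsilon>0$ and is continuous up to $\partial^0\B_1^+\setminus\{0\}$.
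\item[(b)] $\sg$ is an integer and $u\in C^{2\sg}(B_1\setminus\{0\})$ satisfies \eqref{eq} pointwise.
\item[(c)] $\sg\in(0,\frac n2)$ is arbitrary and, for some $\rho\in(0,1]$ and $h_0\in C^1(B_\rho)$, we have $u\in L^p(B_\rho)$ and
\begin{equation}\label{int}
u(x)=\int_{B_\rho}K(x-y)u(y)^p\,dy+h_0(x)\qquad\text{in }B_\rho\setminus\{0\}.
\end{equation}
\end{itemize}
Case (a) is the setting of \cite{YZ}. The continuity is automatic for subcritical $p$ (see \cite{JLX}); for supercritical $p$ it expresses that the singularity is isolated. The local integral formulation (c) follows Jin--Xiong \cite{JX}, and we show below that it contains (a) and (b). We impose no sign on $h_0$ or on the intermediate Laplacians of $u$. The singularity is \emph{removable} if $u$ extends continuously to $0$.

For $0<\operatorname{Re}z<n-2\sg$ put
$$
\Lambda(z)=2^{-2\sg}\frac{\Gamma(\frac z2)\Gamma(\frac{n-2\sg-z}2)}{\Gamma(\frac{z+2\sg}2)\Gamma(\frac{n-z}2)},
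\qquad\text{and let}\qquad A=\Lambda\Big(\frac{2\sg}{p-1}\Big)^{-\frac1{p-1}}.
$$
Let $\bar u(r)$ be the average of $u$ over $\partial B_r$. We can now state the main theorem.

\begin{theorem}\label{T1}
Let $n\ge2$, $0<\sg<\frac n2$ and
\begin{equation}\label{range}
\frac n{n-2\sg}<p<p^*,\qquad p\ne\frac{n+2\sg}{n-2\sg}.
\end{equation}
Let $u$ be a nonnegative solution of \eqref{eq} with a non-removable singularity.
\begin{itemize}
\item[(1)] Estimate \eqref{two} holds, with constants that may depend on $u$, and $u(x)/\bar u(|x|)\to1$ as $x\to0$.
\item[(2)] If $p>\frac{n+2\sg}{n-2\sg}$, or if $\sg\le2$, or more generally if
\begin{equation}\label{cond}
\min\Big\{\sg,\ \frac{2\sg}{p-1}-\frac{n-2\sg}2\Big\}\le2,
\end{equation}
then $|x|^{\frac{2\sg}{p-1}}u(x)\to A$ as $x\to0$.
\end{itemize}
\end{theorem}

\begin{remark}
For $0<\sg\le1$ the critical exponent is covered by \cite{CGS,CJSX}. So the alternative of \cite[Theorem 1.1]{YZ} holds on the whole interval $\frac n{n-2\sg}<p<p^*$. If $n=2$ and $\frac12\le\sg<1$, or if $n=3$ and $\sg=1$, it holds for every $p>\frac n{n-2\sg}$.
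\end{remark}

The next result shows that asymptotic symmetry and the exact limit both fail at $p=p^*$, and that condition \eqref{cond} cannot simply be dropped. We do not decide whether \eqref{two} by itself persists for $p\ge p^*$.

\begin{theorem}\label{T2}
\begin{itemize}
\item[(1)] Let $n-1>2\sg$ and $p=p^*$. For every $b\in B_1$, the function
$$
u(x)=A\Big(\frac{\sqrt{1-|b|^2}}{|x|-b\cdot x}\Big)^{\frac{2\sg}{p-1}}
$$
satisfies $u=K*u^p$ in $\R^n\setminus\{0\}$, and hence solves \eqref{eq}.
\item[(2)] Let $\sg=m$ be a sufficiently large integer and let $n=4m$. For some $p\in(\frac n{n-2\sg},\frac{n+2\sg}{n-2\sg})$, equation \eqref{eq} has a smooth solution $|x|^{-\frac{2\sg}{p-1}}v(\ln|x|)$ with $v$ positive, periodic and nonconstant.
\end{itemize}
\end{theorem}

In \cite{YZ} the upper bound comes from a Liouville theorem, and the lower bound from a monotonicity formula. For supercritical $p$ the Liouville theorem is false, so blowing up at a peak of $u$ gives no contradiction. We prove instead that a quantity measuring the failure of $u^p$ to be ordered with its mirror image is bounded, uniformly over all hyperplanes (Proposition \ref{refl}). Under blow up this bound tends to zero exactly when $p<p^*$. Hence every blow up limit, at any centers and scales, is radial and nonincreasing. A violation of the upper bound would produce a limit with two singular points, which is impossible.

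The proof of the reflection estimate cuts the superlevel sets of $u^p$ into parallel intervals, and uses that the force between two such intervals has the sign of the difference of their midpoints. This idea is taken from earlier work. It underlies the symmetry proofs by continuous Steiner symmetrization of Brock \cite{Br} and, for interaction kernels, of Carrillo--Hittmeir--Volzone--Yao \cite{CHVY}. It is central to OpenAI's proof of the Lane--Emden conjecture \cite{OA}, and Guo--Hu--Peng--Yuan \cite{GHPY} use it to prove radial symmetry of entire solutions of the critical Lane--Emden system. What we add is a local estimate which needs no control of the energy at the singular point, together with the blow up analysis built on it. For the exact limit we adapt Popov's frequency method \cite{Po} from control theory.

Section 2 collects the preliminary facts and reduces the problem to \eqref{int}. In Section 3 we prove the reflection estimate, study the blow up limits, derive the upper and lower bounds, and finally prove Theorems \ref{T1} and \ref{T2}.

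\section{Preliminaries}
Throughout the paper $p>\frac n{n-2\sg}$, and
$$
\alpha=\frac{n-2\sg}2,\qquad\beta=\frac{2\sg}{p-1},\qquad a=\alpha-\beta,\qquad\gamma=\alpha+a=n-p\beta .
$$
Thus $\beta,\gamma>0$ and $\beta+\gamma=2\alpha$. The exponent $p$ is supercritical if $a>0$ and subcritical if $a<0$. Condition \eqref{range} says that $a<\frac12$ and $a\ne0$. Constants $c,C$ may depend on $u$.

We need two known results. The first is the composition formula of M. Riesz \cite[Chapter I]{La}, extended to complex $z$ by analyticity.

\begin{proposition}\label{riesz}
If $0<\operatorname{Re}z<n-2\sg$, then $K*|x|^{-z-2\sg}=\Lambda(z)|x|^{-z}$ for $x\neq0$, and the integral converges absolutely.
\end{proposition}

The second is the B\^ocher type theorem of Jin--Li--Xiong \cite{JLX}.

\begin{proposition}\label{bocher}
Let $0<\sg<1$. Let $V>0$ belong to $W^{1,2}(t^{1-2\sg},\B_R^+\setminus\overline{\B_\epsilon^+})$ for all $\epsilon>0$, and be a weak solution of $\operatorname{div}(t^{1-2\sg}\nabla V)=0$ in $\B_R^+$ with $\frac{\partial V}{\partial\nu^\sg}=0$ on $B_R\setminus\{0\}$. Then $V=b|X|^{2\sg-n}+\Psi$, where $b\ge0$ and $\Psi$ is a weak solution of the same problem across the origin.
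\end{proposition}

We next reduce the three notions of solution to one.

\begin{proposition}\label{red}
A solution in the sense (a) or (b) is a solution in the sense (c).
\end{proposition}
\begin{proof}
(a) Let $g_\epsilon=u^p\mathbf 1_{\{\epsilon<|y|<1/8\}}$, $m_\epsilon=\int g_\epsilon$ and
$$
V_\epsilon(X)=c_{n,\sg}\int|X-(y,0)|^{-2\alpha}g_\epsilon(y)\,dy .
$$
This is the extension of $K*g_\epsilon$, so $\partial V_\epsilon/\partial\nu^\sg=\kappa_\sg g_\epsilon$. For $\delta>0$, the function $U-V_\epsilon+\delta|X|^{-2\alpha}$ is a supersolution of the homogeneous Neumann problem away from $0$, and it tends to $+\infty$ at $0$. We apply the weak maximum principle and let $\delta\to0$ to get
$$
U-V_\epsilon\ge-\max_{|X|=3/4}V_\epsilon\ge-c_{n,\sg}(5/8)^{-2\alpha}m_\epsilon\qquad\text{in }\B_{3/4}^+ .
$$
At a fixed point $X_0$ with $|X_0|=\frac18$ we have $V_\epsilon(X_0)\ge c_{n,\sg}(1/4)^{-2\alpha}m_\epsilon$. Hence $m_\epsilon\le CU(X_0)$, and $u\in L^p(B_{1/8})$.

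Let $V=\lim_{\epsilon\to0}V_\epsilon$. Then $U-V$ is bounded below and solves the homogeneous problem in $\B^+_{1/8}$ away from $0$. Proposition \ref{bocher}, applied after adding a constant, gives $U-V=b|X|^{-2\alpha}+\Psi$. Since $V\ge0$, $u\in L^p(B_{1/8})$ and $2\alpha p>n$, we have $b=0$. The homogeneous problem is invariant under translations in $x$, so difference quotients and the H\"older estimate \cite{JLX} show that $h_0=\Psi(\cdot,0)$ is smooth.

(b) Let $\varphi_\epsilon\in C_c^\infty(B_{3/4})$ be a standard cut-off function, equal to $0$ in $B_\epsilon$ and to $1$ in $B_{1/2}\setminus B_{2\epsilon}$. Test \eqref{eq} with $\varphi_\epsilon^N$, where $N\ge2\sg p'$ is an integer and $p'=\frac p{p-1}$. H\"older's inequality gives
$$
\int u^p\varphi_\epsilon^N\le C\big(1+\epsilon^{n/p'-2\sg}\big)\Big(\int u^p\varphi_\epsilon^N\Big)^{1/p}.
$$
Since $n/p'>2\sg$, it follows that $u\in L^p(B_{1/2})$. Now test with $\varphi_\epsilon\psi$, where $\psi\in C_c^\infty(B_{1/2})$. The terms containing derivatives of $\varphi_\epsilon$ are $O(\epsilon^{n/p'-2\sg})$, so \eqref{eq} holds in the sense of distributions in $B_{1/2}$. Therefore $u-K*(u^p\mathbf 1_{B_{1/2}})$ is polyharmonic, hence smooth, in $B_{1/2}$.
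\end{proof}

From now on $u$ satisfies \eqref{int}. Replacing $u$ by $\rho^\beta u(\rho\,\cdot)$, we take $\rho=1$. Convolution with $K$ locally raises H\"older exponents by any amount less than $2\sg$. So finitely many applications of \eqref{int} give $u\in C^1(B_1\setminus\{0\})$. Fix $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ in $B_{3/4}$, and set
$$
f=\eta u^p,\qquad P=K*f,\qquad M(x,r)=r^{-\gamma}\int_{B_r(x)}f .
$$
Then $f\in L^1(\R^n)\cap C^1(\R^n\setminus\{0\})$ has compact support, $P$ is bounded outside each neighborhood of $0$, and
\begin{equation}\label{uP}
u=P+h\quad\text{in }B_{1/2}\setminus\{0\},\qquad h\in C^1(\overline{B_{1/2}}).
\end{equation}
In particular,
\begin{equation}\label{Pf}
P\le C(1+f^{1/p})\qquad\text{in }\R^n\setminus\{0\}.
\end{equation}
The following is a standard consequence of positivity.

\begin{proposition}\label{morrey}
$M(x,r)\le C$ for all $x\in\R^n$ and $r>0$.
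\end{proposition}
\begin{proof}
Let $m=\int_{B_r(x)}f$, and suppose first that $B_r(x)\subset B_{1/2}$. By \eqref{uP}, $u\ge cr^{-2\alpha}m-C$ in this ball. So either $m\le Cr^{2\alpha}\le Cr^\gamma$, or $m\ge cr^n(r^{-2\alpha}m)^p$. The second inequality also gives $m\le Cr^\gamma$, since $2\alpha p-n=(p-1)\gamma$. Any other ball with $r\le\frac18$ lies outside $B_{1/4}$, where $f$ is bounded. For $r>\frac18$ we use $f\in L^1$.
\end{proof}

Finally we record the Fowler form of the limit equation $W=K*W^p$. For $W(x)=|x|^{-\beta}v(s,\theta)$, with $s=\ln|x|$ and $\theta=x/|x|$, it reads
\begin{equation}\label{fowler}
v(s,\theta)=c_{n,\sg}\int_\R\int_{\Sp}\frac{e^{-a(s-s')}\,v(s',\theta')^p}{(2\cosh(s-s')-2\theta\cdot\theta')^{\alpha}}\,d\theta'ds' .
\end{equation}
For radial $W$ this becomes
\begin{equation}\label{conv}
v=G*v^p\quad\text{on }\R,\qquad G(s)=e^{-as}G_0(s),
\end{equation}
where $G_0$ is positive and even. By Proposition \ref{riesz},
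\begin{equation}\label{symbol}
\int_\R G(s)e^{\lambda s}\,ds=\Lambda(\beta+\lambda)\qquad\text{for }-\beta<\operatorname{Re}\lambda<\gamma .
\end{equation}
In particular $\int G=\Lambda(\beta)=A^{1-p}$, $\int G_0=\Lambda(\alpha)$, and $\int_{|s|>R}G\le Ce^{-cR}$.

\section{Classification of Isolated Singularities}
We begin with the reflection estimate. For $e\in\Sp$ and $\lambda\in\R$ let
$$
H=H_{e,\lambda}=\{x\cdot e>\lambda\},\qquad H'=\{x\cdot e<\lambda\},\qquad x^H=x-2(x\cdot e-\lambda)e .
$$
For a function $g$ write $g^H(x)=g(x^H)$, and define
$$
\D(g;H)=\int_H\int_{H'}(g-g^H)_+(x)\,(g-g^H)_+(y)\,\frac{(x-y)\cdot e}{|x-y|^{n-2\sg+2}}\,dy\,dx .
$$
The kernel is positive. Hence $\D(g;H)=0$ if and only if $g\le g^H$ a.e. in $H$ or $g\le g^H$ a.e. in $H'$. The next proposition needs no upper restriction on $p$.

\begin{proposition}\label{refl}
There is a constant $C$ such that $\D(f;H)\le C$ for every half-space $H$.
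\end{proposition}
\begin{proof}
Since $\D(f;H)=\D(f;H')$, we may assume $\lambda\ge0$. By Fatou's lemma it suffices to treat $\lambda>0$. Choose coordinates $x=(x_1,x')$ with $e=e_1$. Constants written $C$ are independent of $e$ and $\lambda$.

\emph{Step 1: intervals.} For $x'\ne0$ and $\ell>0$, the part of $\{f>\ell\}$ on the line $\R\times\{x'\}$ is a countable union of disjoint bounded open intervals. For such an interval $I$, of level $\ell$, let $x_I^-,x_I^+\in\R^n$ be its left and right endpoints, and let $m_I$ be the first coordinate of its midpoint. Note that $f(x_I^\pm)=\ell$. We integrate over all these intervals with the measure
$$
\int\Phi(I)\,d\mu(I)=\int_0^\infty\int_{\R^{n-1}}\sum_I\Phi(I)\,dx'\,d\ell .
$$
Equivalently, $d\mu=|I(x,\ell)|^{-1}dx\,d\ell$ on $\{x'\neq0,\ 0<\ell<f(x)\}$, where $I(x,\ell)$ is the interval of level $\ell$ containing $x$. The first coordinates of its endpoints are semicontinuous in $(x,\ell)$, so all functions below are measurable. The layer cake formula and the one-dimensional area formula give, for $\phi\ge0$ and Borel sets $E$,
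\begin{equation}\label{layer}
\int\Big(\int_I\phi\,dx_1\Big)d\mu(I)=\int_{\R^n}\phi f,\qquad
\mu\{I:x_I^\pm\in E\}\le\int_E|\partial_1f|\quad\text{for each sign}.
\end{equation}

We claim that
\begin{equation}\label{force}
\int|P(x_I^-)-P(x_I^+)|\,d\mu(I)\le C .
\end{equation}
If both endpoints of $I$ lie in $B_{1/2}$, then $u(x_I^-)=u(x_I^+)=\ell^{1/p}$. By \eqref{uP} the integrand is then $|h(x_I^-)-h(x_I^+)|\le C|I|$, and $\int|I|\,d\mu=\int f$. If an endpoint lies outside $B_{1/2}$, then $\ell\le\sup_{|x|\ge1/2}f$, so $P(x_I^\pm)\le C$ by \eqref{Pf}. By \eqref{layer} these intervals have total measure at most $2\int_{|x|\ge1/2}|\nabla f|$. This proves \eqref{force}.

\emph{Step 2: balance of forces.} For bounded intervals $I,J$ on distinct lines parallel to $e_1$, set
$$
F(I,J)=-\int_I\int_J\partial_1K(x-y)\,dy_1dx_1=\int_J\big[K(x_I^--y)-K(x_I^+-y)\big]dy_1 .
$$
Since $n\ge2$, pairs on the same line form a null set. Clearly $F(I,J)=-F(J,I)$. Along the line of $I$, the function $x_1\mapsto\int_JK(x-y)\,dy_1$ is a nonincreasing function of $|x_1-m_J|$. Therefore
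\begin{equation}\label{sign}
F(I,J)\ge0\qquad\text{whenever }m_I\ge m_J .
\end{equation}
Moreover, by \eqref{layer},
$$
\int F(I,J)\,d\mu(J)=P(x_I^-)-P(x_I^+),\qquad\int|F(I,J)|\,d\mu(J)\le P(x_I^-)+P(x_I^+).
$$

Let $\A=\{I:m_I>\lambda\}$. The right endpoint of each $I\in\A$ lies in $H$, which has positive distance from the origin. Hence $\mu(\A)\le\int_H|\partial_1f|<\infty$, and the levels of these intervals do not exceed $\sup_Hf<\infty$. By \eqref{Pf}, both $P(x_I^-)$ and $P(x_I^+)$ are bounded on $\A$. These bounds depend on $\lambda$, but we use them only to conclude that $F$ is absolutely integrable over $\{I\in\A\}$. By antisymmetry its integral over $\A\times\A$ vanishes. Thus \eqref{force} gives
\begin{equation}\label{tension}
\int_\A\int_{\A^c}F(I,J)\,d\mu(J)\,d\mu(I)=\int_\A\big[P(x_I^-)-P(x_I^+)\big]d\mu(I)\le C .
\end{equation}

\emph{Step 3: reflection.} Split each interval $I$ into $I\cap I^H$ and $\hat I=I\setminus I^H$. The first part is empty or has midpoint coordinate $\lambda$. If $I\in\A$, then $\hat I$ is an interval in $\overline H$. If $J\notin\A$, then $\hat J$ is a possibly empty interval in $\overline{H'}$. Since $F$ is additive in each argument, \eqref{sign} gives
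$$
F(I,J)\ge F(\hat I,\hat J)=2\alpha c_{n,\sg}\int_{\hat I}\int_{\hat J}\frac{x_1-y_1}{|x-y|^{n-2\sg+2}}\,dy_1dx_1\qquad(I\in\A,\ J\notin\A),
$$
and the last integrand is nonnegative.

Let $x\in H$ and $f(x^H)<\ell<f(x)$. The interval $I=I(x,\ell)$ contains $x$ but not $x^H$, so $I\in\A$ and $x\in\hat I$. These levels $\ell$ have measure $(f-f^H)_+(x)$. Likewise, if $y\in H'$ and $f(y^H)<\ell<f(y)$, then $J=I(y,\ell)\notin\A$ and $y\in\hat J$. By Tonelli's theorem, the left side of \eqref{tension} is at least $2\alpha c_{n,\sg}\D(f;H)$.
\end{proof}

We assume \eqref{range} from here until the end of the proof of Theorem \ref{T1}. By a \emph{profile} with center $z$ we mean a positive solution of $W=K*W^p$ which is a nonincreasing function of $|x-z|$ and for which
$$
v(s):=e^{\beta s}W(z+e^se_1)
$$
is bounded on $\R$. Note that monotonicity alone gives
\begin{equation}\label{mono}
|B_1|\,v(\ln r)^p\le r^{-\gamma}\int_{B_r(z)}W^p .
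\end{equation}

We now show that every nontrivial blow up limit is a profile. No pointwise bound on $u$ is available yet, so we must also rule out concentration of $u^p$. Step 2 below is a variant of the familiar characterization of radial functions by reflections; compare \cite{BS}.

\begin{proposition}\label{comp}
Let $x_k\to0$ and $r_k\to0^+$, and set
$$
u_k(y)=r_k^\beta u(x_k+r_ky),\qquad f_k(y)=r_k^{p\beta}f(x_k+r_ky).
$$
Along a subsequence, $f_k\to W^p$ in $L^1_{loc}(\R^n)$, where $W\equiv0$ or $W$ is a profile. Moreover, $u_k\to W$ locally uniformly in every open set on which the $u_k$ are uniformly bounded for large $k$.
\end{proposition}
We call $W$ a blow up limit at $(x_k,r_k)$. Along the subsequence, $M(x_k,Rr_k)\to R^{-\gamma}\int_{B_R}W^p$ for every $R>0$.

\begin{proof}
\emph{Step 1: a weak limit.} On each fixed ball we have $f_k=u_k^p$ and $u_k=K*f_k+O(r_k^\beta)$ for large $k$. Proposition \ref{morrey} and a dyadic summation give
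\begin{equation}\label{tail}
\int_{B_R(x)}f_k\le CR^\gamma,\qquad\int_{|x-y|>R}K(x-y)f_k(y)\,dy\le CR^{-\beta}
\end{equation}
for all $x$ and $R$. Along a subsequence, $f_k\,dx$ converges weakly to a measure $\omega$ satisfying the same bounds. Put $W=K*\omega$.

Let $K_\delta=\min\{K,c_{n,\sg}\delta^{-2\alpha}\}$. By \eqref{tail}, $K_\delta*f_k\to K_\delta*\omega$ locally uniformly. The difference $K-K_\delta$ is supported in $\overline{B_\delta}$ and has $L^1$ norm $O(\delta^{2\sg})$. Hence $u_k\to W$ in $L^1_{loc}$, and locally uniformly in open sets where the $u_k$ are bounded. Passing to a further subsequence, we have $f_k\to W^p$ a.e., and $W^p\,dx\le\omega$ by Fatou's lemma.

If $\omega=0$ we are done. Otherwise $W$ is positive and lower semicontinuous. The average of $K(\cdot-y)$ over $B_r(x)$ is at most $CK(x-y)$. So at every point $W$ is the limit of its averages over small balls, by dominated convergence where $W$ is finite and by Fatou's lemma elsewhere. Consequently, an inequality between $W$ and $W^H$ that holds a.e. in a half-space holds everywhere in it.

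\emph{Step 2: symmetry.} A change of variables and Proposition \ref{refl} give
\begin{equation}\label{small}
\D(f_k;H)=r_k^{1-2a}\,\D(f;x_k+r_kH)\le Cr_k^{1-2a}\to0 .
\end{equation}
Here we have used $p<p^*$. By Fatou's lemma, $\D(W^p;H)=0$ for all $H$.

Call $H$ \emph{light} if $W\le W^H$ in $H$. We have shown that at least one of $H,H'$ is light. Both are light exactly when $\partial H$ is a hyperplane of symmetry of $W$. The set of $(e,\lambda)$ for which $H_{e,\lambda}$ is light is closed, because $W^H$ depends continuously on $(e,\lambda)$ in $L^1_{loc}$.

By H\"older's inequality $\int_{B_R}W\le CR^{n-\beta}$, so $\int_{|x|>1}W|x|^{-n}<\infty$. Polar coordinates show that almost every direction $e$ is \emph{good}, in the sense that
$$
\liminf_{\tau\to+\infty}W(\tau e)=\liminf_{\tau\to-\infty}W(\tau e)=0 .
$$
For good $e$, the positive lower semicontinuous function $\tau\mapsto W(\tau e)$ is neither monotone nor periodic. The closed sets $\{\lambda:H_{e,\lambda}\text{ is light}\}$ and $\{\lambda:H'_{e,\lambda}\text{ is light}\}$ cover $\R$. Neither is all of $\R$, since that would make $W(\tau e)$ monotone. So they intersect, and $W$ has a hyperplane of symmetry normal to $e$. It is unique, since two parallel ones would make $W(\tau e)$ periodic.

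Choose an orthonormal basis of good directions. The corresponding hyperplanes meet at a point $z$, and $W(2z-x)=W(x)$. By uniqueness, the hyperplane of symmetry normal to any good direction is invariant under $x\mapsto2z-x$, so it contains $z$. By closedness, every hyperplane through $z$ is a hyperplane of symmetry. Thus $W$ is radial about $z$.

For good $e$ and $\lambda>z\cdot e$, exactly one of $H_{e,\lambda},H'_{e,\lambda}$ is light. By connectedness it is the same one for all these $\lambda$. It is not $H'_{e,\lambda}$, since $W$ would then be nondecreasing in $|x-z|$. Hence $W$ is nonincreasing in $|x-z|$. By \eqref{mono} and \eqref{tail}, $v$ is bounded.

\emph{Step 3: strong convergence.} Translate so that $z=0$, and let $H=H_{e,\lambda}$ with $\lambda>0$. By Step 2 and radial symmetry, $H'$ is not light. Fatou's lemma then gives a compact set $E\subset H'$ with $\liminf\int_E(f_k-f_k^H)_+>0$. For bounded $Q\subset H$, the kernel of $\D$ has a positive lower bound on $Q\times E$. So \eqref{small} implies
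\begin{equation}\label{oneside}
\int_Q(f_k-f_k^H)_+\to0 .
\end{equation}

Fix $x_0\ne0$. Choose a ball $Q$ around $x_0$ and a neighborhood $\mathcal N$ of $(x_0/|x_0|,|x_0|/2)$ in $\Sp\times(0,\infty)$ such that $|x_0|/4\le x\cdot e-\lambda\le|x_0|$ for $x\in Q$ and $(e,\lambda)\in\mathcal N$. Using polar coordinates centered at $x\in Q$, we get
$$
\frac1{|\mathcal N|}\int_{\mathcal N}f_k\big(x-2(x\cdot e-\lambda)e\big)\,de\,d\lambda\le C\int_{B_{2|x_0|}(x)}f_k\le L,
$$
with $L$ independent of $k$ and $x$. By Jensen's inequality, \eqref{oneside} and dominated convergence,
$$
\int_Q(f_k-L)_+\le\frac1{|\mathcal N|}\int_{\mathcal N}\int_Q\big(f_k-f_k^{H_{e,\lambda}}\big)_+\,dx\,de\,d\lambda\to0 .
$$
Together with the a.e. convergence, this gives $f_k\to W^p$ in $L^1(Q)$. Since $\int_{B_r}f_k\le Cr^\gamma$, the convergence holds in $L^1_{loc}(\R^n)$. Thus $\omega=W^p\,dx$, and $W$ is a profile.
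\end{proof}

The next proposition contains the two Liouville type properties of profiles that we need. In part (1), the condition $as\to+\infty$ means $|x-z|\to\infty$ in the supercritical case and $x\to z$ in the subcritical case.

\begin{proposition}\label{liou}
Let $W$ be a profile, with $v$ as above.
\begin{itemize}
\item[(1)] $\limsup_{as\to+\infty}v(s)\ge A$.
\item[(2)] If $\inf v>0$ and $\min\{\sg,|a|\}\le2$, then $v\equiv A$.
\end{itemize}
\end{proposition}
\begin{proof}
The function $v$ solves \eqref{conv}. Write $G=G_1+G_2$ with $G_2\in C_c^\infty(\R)$ and $p\|v\|_\infty^{p-1}\|G_1\|_{L^1}\le\frac12$. Then
$$
\|v(\cdot+\tau)-v\|_\infty\le\tfrac12\|v(\cdot+\tau)-v\|_\infty+C|\tau|,
$$
so $v$ is Lipschitz on $\R$.

(1) Suppose that the upper limit $L$ is less than $A$. By \eqref{conv}, $L\le A^{1-p}L^p$, and so $L=0$. Choose $\delta>0$ with $\delta\max\{\Lambda(\beta),\Lambda(\alpha)\}\le\frac12$. Then $v^p\le\delta v+Ce^{-as}$ on $\R$. Since $G*1=\Lambda(\beta)$ and $G*e^{-as}=\Lambda(\alpha)e^{-as}$, iterating the inequality $v\le\delta\,G*v+Ce^{-as}$ gives $v\le2Ce^{-as}$.

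Hence $w=e^{as}v$ is bounded. It satisfies $w=G_0*g$, where
$$
g=e^{as}v^p=e^{-(p-1)as}w^p\le C\min\{e^{as},e^{-(p-1)as}\}.
$$
So $g$ decays exponentially at both ends. Since $W$ is nonincreasing, $g'\le(\alpha+2\sg)g$. Thus $(g')_+\in L^1$, and then $g'\in L^1$ because $g$ is bounded. It follows that $w'=G_0*g'\in L^1$. As $G_0$ is even,
$$
\int gw'=\int wg'=-\int gw' .
$$
We arrive at the Pohozaev type identity
$$
0=\int gw'=\frac1{p+1}\int e^{-(p-1)as}(w^{p+1})'=\frac{(p-1)a}{p+1}\int gw .
$$
This is impossible, since $a\ne0$ and $gw>0$.

(2) By \eqref{symbol}, $\hat G(\xi):=\int G(s)e^{-i\xi s}ds=\Lambda(\beta-i\xi)\ne0$. We claim that $\xi\operatorname{Im}\hat G(\xi)$ has one strict sign on $\R\setminus\{0\}$. This function is even, so let $\xi>0$. Euler's product for $\Gamma$ shows that an argument of $\hat G(\xi)$ is
$$
\Theta=\sum_{j\ge0}\big[\psi(2j)-\psi(2j+2\sg)\big],\qquad\psi(y)=\int_{\beta+y}^{\gamma+y}\frac{\xi\,d\tau}{\xi^2+\tau^2}.
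$$
Suppose $a>0$. Then $\psi$ is strictly decreasing on $[0,\infty)$ with values in $(0,\frac\pi2)$, so $\Theta>0$. If $\sg\le2$, then
$$
\Theta\le\sum_j[\psi(2j)-\psi(2j+4)]=\psi(0)+\psi(2)<\pi .
$$
If $a\le2$, the intervals $(\beta+2j,\gamma+2j)$ cover each point of $(0,\infty)$ at most twice, so $\Theta<\sum_j\psi(2j)\le\pi$. For $a<0$ we interchange $\beta$ and $\gamma$ and find $-\pi<\Theta<0$. This proves the claim.

Now let $g=v^p-A^p$, so that $v'=G*g'$. For $T>1$ let $g_T=\chi_Tg$, where $\chi_T(s)=\min\{1,(T+1-|s|)_+\}$. By Plancherel's theorem,
$$
D_T:=\int g_T\,(G*g_T')\,ds=-\frac1{2\pi}\int\xi\operatorname{Im}\hat G(\xi)\,|\hat g_T(\xi)|^2\,d\xi .
$$
Let $\varphi$ be any function with $\hat\varphi\in C_c^\infty(\R\setminus\{0\})$. The claim gives $\|\varphi*g_T\|_{L^2}^2\le C_\varphi|D_T|$, and therefore
\begin{equation}\label{band}
\|\varphi*g\|_{L^2}^2\le C_\varphi\liminf_{T\to\infty}|D_T| .
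\end{equation}
The function $g_T'-g'$ is bounded uniformly in $T$ and vanishes on $(-T,T)$. Also $gv'=(\Phi(v))'$, where $\Phi(y)=\frac{y^{p+1}}{p+1}-A^py$. Using the exponential tails of $G$, we obtain
\begin{equation}\label{bdry}
\big|D_T-\Phi(v(T))+\Phi(v(-T))\big|\le C\int_\R|g(s)|\,e^{-c\left||s|-T\right|}\,ds .
\end{equation}
In particular $D_T$ is bounded. So $\varphi*g$ lies in $L^2$ and, being Lipschitz, tends to $0$ at $\pm\infty$.

Let $v_\infty$ be a locally uniform limit of translates $v(\cdot+s_j)$ with $|s_j|\to\infty$. Then $\varphi*(v_\infty^p-A^p)=0$ for all $\varphi$ as above. The bounded function $v_\infty^p-A^p$ thus has Fourier transform supported in $\{0\}$, and is constant. Since $v_\infty$ is positive and solves \eqref{conv}, $v_\infty=A$. Hence $v(s)\to A$ as $s\to\pm\infty$.

Now \eqref{bdry} gives $D_T\to0$, and \eqref{band} gives $\varphi*g=0$ for all $\varphi$. So $g$ is constant, and $v\equiv A$.
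\end{proof}

In the supercritical case, part (1) implies that mass present at one scale persists at larger scales.

\begin{proposition}\label{pers}
Let $a>0$, $x_k\to0$ and $0<\rho_k\le r_k\to0$. If $\liminf M(x_k,\rho_k)>0$, then $\liminf M(x_k,r_k)>0$.
\end{proposition}
\begin{proof}
Otherwise, along a subsequence, $M(x_k,r_k)\to0$ and $M(x_k,\rho_k)>\epsilon$ for some $0<\epsilon<|B_1|A^p$. Let $s_k$ be the largest number in $[\rho_k,r_k]$ with $M(x_k,s_k)=\epsilon$. Then $M(x_k,\cdot)\le\epsilon$ on $[s_k,r_k]$. Also $s_k/r_k\to0$, because $\epsilon s_k^\gamma\le r_k^\gamma M(x_k,r_k)$. A blow up limit $W$ at $(x_k,s_k)$ therefore satisfies
$$
\int_{B_1}W^p=\epsilon,\qquad\int_{B_R}W^p\le\epsilon R^\gamma\quad\text{for all }R\ge1 .
$$
So $W$ is a profile, with some center $z$. Since $B_r(z)\subset B_{r+|z|}$, \eqref{mono} gives $\limsup_{s\to+\infty}v^p\le\epsilon/|B_1|<A^p$. This contradicts Proposition \ref{liou}(1).
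\end{proof}

We can now prove the upper bound.

\begin{proposition}\label{upper}
$u(x)\le C|x|^{-\beta}$ in $B_{1/2}\setminus\{0\}$.
\end{proposition}
\begin{proof}
Suppose that $|y_k|^\beta u(y_k)\to\infty$ for some $y_k\to0$. We select peaks as in \cite{CJSX,YZ}. Let $x_k$ maximize $(\frac{|y_k|}2-|x-y_k|)^\beta u(x)$ over $|x-y_k|\le\frac{|y_k|}2$, and put
$$
2\delta_k=\frac{|y_k|}2-|x_k-y_k|,\qquad\rho_k=u(x_k)^{-1/\beta}.
$$
Then $x_k\to0$, $\delta_k\le|x_k|/2$, $\delta_k/\rho_k\to\infty$, and $u\le2^\beta u(x_k)$ in $B_{\delta_k}(x_k)$. By Proposition \ref{comp}, a blow up limit $W_0$ at $(x_k,\rho_k)$ is a bounded profile with $W_0(0)=1$. Its function $v$ tends to $0$ as $s\to-\infty$. If $a<0$, this contradicts Proposition \ref{liou}(1).

Let $a>0$. Along the subsequence, $M(x_k,\rho_k)\to\int_{B_1}W_0^p>0$. There are $c,r_0>0$ and $k_0$ such that
\begin{equation}\label{peak}
M(x_k,r)\ge c\qquad\text{for }k\ge k_0,\ \rho_k\le r\le r_0 .
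\end{equation}
Indeed, otherwise we could find a subsequence and $\rho_k\le r_k\to0$ with $M(x_k,r_k)\to0$, contrary to Proposition \ref{pers}. Letting $k\to\infty$ in \eqref{peak} with $r$ fixed, we get
\begin{equation}\label{origin}
M(0,r)\ge c\qquad\text{for }0<r\le r_0 .
\end{equation}

We may assume that $x_k/|x_k|\to e$. Let $W$ be a blow up limit at $(0,|x_k|)$. Since $\rho_k/|x_k|\to0$, \eqref{peak} and \eqref{origin} give
$$
\int_{B_r(e)}W^p\ge cr^\gamma\quad\text{and}\quad\int_{B_r(0)}W^p\ge cr^\gamma\qquad\text{for all }r>0 .
$$
As $\gamma<n$, the profile $W$ is unbounded both near $e$ and near $0$. But a profile is bounded away from its center. This is a contradiction.
\end{proof}

Next we prove the lower bound.

\begin{proposition}\label{lower}
If $\limsup_{x\to0}|x|^\beta u(x)>0$, then $\liminf_{x\to0}|x|^\beta u(x)>0$.
\end{proposition}
\begin{proof}
Take $y_k\to0$ with $|y_k|^\beta u(y_k)\ge c$, and let $\rho_k=|y_k|$. By Propositions \ref{comp} and \ref{upper}, a subsequence of the rescalings at $(0,\rho_k)$ converges uniformly on $\partial B_1$. So the limit is a profile, and $\liminf M(0,\rho_k)>0$ along this subsequence.

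We claim that $\liminf_{r\to0}M(0,r)>0$. Suppose instead that $M(0,r_k)\to0$ for some $r_k\to0$. If $a>0$, we pass to subsequences with $\rho_k\le r_k$ and contradict Proposition \ref{pers}.

If $a<0$, we pass to subsequences with $r_k\le\rho_k$ and $M(0,\rho_k)>\epsilon$, where $0<\epsilon<|B_1|A^p$. Let $s_k$ be the smallest number in $[r_k,\rho_k]$ with $M(0,s_k)=\epsilon$. Fix $0<R\le1$. If $Rs_k\ge r_k$, then $M(0,Rs_k)\le\epsilon$. If $Rs_k<r_k$, then $M(0,Rs_k)\le R^{-\gamma}M(0,r_k)$, which tends to $0$. Hence a blow up limit $W$ at $(0,s_k)$ satisfies
$$
\int_{B_1}W^p=\epsilon,\qquad\int_{B_R}W^p\le\epsilon R^\gamma\quad\text{for }0<R\le1 .
$$
So $W$ is a profile, with some center $z$. If $z=0$, then \eqref{mono} gives $\limsup_{s\to-\infty}v<A$. If $z\ne0$, then $W$ is bounded near $z$ by Proposition \ref{upper}, and $v\to0$ as $s\to-\infty$. Both cases contradict Proposition \ref{liou}(1), and the claim follows.

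By the claim and \eqref{uP}, for small $|x|$,
$$
u(x)\ge c_{n,\sg}(2|x|)^{-2\alpha}\int_{B_{|x|}}f-C\ge c|x|^{-\beta}-C .
$$
This proves the proposition.
\end{proof}

It remains to give a criterion for removability.

\begin{proposition}\label{remov}
If $|x|^\beta u(x)\to0$ as $x\to0$, then the singularity is removable.
\end{proposition}
\begin{proof}
Let $\tau=\sg/p$, so that $0<\tau<\beta$. Choose $\delta>0$ with $\delta\max\{\Lambda(\beta),\Lambda(\tau)\}\le\frac12$, and then $r<\frac12$ such that $u^{p-1}\le\delta|x|^{-2\sg}$ in $B_r\setminus\{0\}$. By \eqref{uP}, the function $\tilde u=u\mathbf 1_{B_r}$ satisfies
$$
\tilde u\le\delta K*(|x|^{-2\sg}\tilde u)+C|x|^{-\tau}\quad\text{and}\quad\tilde u\le C|x|^{-\beta}\qquad\text{in }\R^n\setminus\{0\}.
$$
Iterating with Proposition \ref{riesz}, we get $\tilde u\le2^{-N}C|x|^{-\beta}+2C|x|^{-\tau}$ for every $N$. Hence $f\le C|x|^{-\sg}$, and $f\in L^q(\R^n)$ for some $q>\frac n{2\sg}$. Then $P$ is continuous on $\R^n$, and $u=P+h$ extends continuously to $0$.
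\end{proof}

\noindent{\bf Proof of Theorem \ref{T1}.}
By Proposition \ref{red} we may assume \eqref{int}. The upper bound in \eqref{two} is Proposition \ref{upper}. Since the singularity is not removable, Propositions \ref{remov} and \ref{lower} give the lower bound.

Let $r_k\to0$ be arbitrary. By Proposition \ref{comp} and \eqref{two}, a subsequence of $r_k^\beta u(r_k\,\cdot)$ converges, uniformly on $\partial B_1$, to a profile $W$ with
$$
c_1|x|^{-\beta}\le W(x)\le c_2|x|^{-\beta}\qquad\text{in }\R^n\setminus\{0\}.
$$
Its center must be $0$, so $W$ is a positive constant on $\partial B_1$. As the sequence was arbitrary, $u(x)/\bar u(|x|)\to1$.

Since $a<\frac12$, condition \eqref{cond} is equivalent to $\min\{\sg,|a|\}\le2$. Under this condition Proposition \ref{liou}(2) gives $W=A|x|^{-\beta}$ for every such limit. Therefore $|x|^\beta u(x)\to A$.
\hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{T2}.}
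(1) Here $a=\frac12$ and $\beta=\frac{n-1-2\sg}2$. Symmetrizing in $s$ and substituting $y=2\sinh(s/2)$, we find
$$
\int_\R\frac{e^{-s/2}\,ds}{(2\cosh s-2\theta\cdot\theta')^\alpha}=\int_\R\frac{dy}{(y^2+|\theta-\theta'|^2)^\alpha}=\frac C{|\theta-\theta'|^{n-1-2\sg}} .
$$
So for $v$ independent of $s$, equation \eqref{fowler} becomes
$$
v(\theta)=C'\int_{\Sp}\frac{v(\theta')^{p^*}}{|\theta-\theta'|^{n-1-2\sg}}\,d\theta' .
$$
This is the conformally invariant equation on $\Sp$ studied by Lieb \cite{Lieb}. If $T$ is a M\"obius map of $\Sp$ with conformal factor $|T'|$, then $|T\theta-T\theta'|^2=|T'(\theta)||T'(\theta')||\theta-\theta'|^2$. Hence $v\mapsto|T'|^\beta\,v\circ T$ preserves solutions. We apply this to $v\equiv A$ and to a map with $|T'(\theta)|=\sqrt{1-|b|^2}/(1-b\cdot\theta)$.

(2) Now $\alpha=m$ and $p=1+\frac{2m}{m-a}$. The subcritical range $2<p<3$ corresponds to $-m<a<0$. Let $\mu_j=m+2j$. For $u=|x|^{-\beta}v(\ln|x|)$, equation \eqref{eq} is the autonomous ODE
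$$
\prod_{j=0}^{m-1}\Big(\mu_j^2-\Big(a+\frac d{ds}\Big)^2\Big)v=v^p .
$$
The eigenvalues $\lambda$ of its linearization at $v=A$ are the roots of
\begin{equation}\label{char}
\prod_{j=0}^{m-1}\frac{\mu_j^2-(a+\lambda)^2}{\mu_j^2-a^2}=p .
\end{equation}
Let $S=\sum_j\mu_j^{-2}\ge\frac1{9m}$, and write $a=-\tau/\sqrt S$ and $\lambda=\zeta/\sqrt S$. The numbers $(S\mu_j^2)^{-1}$ have sum $1$ and are at most $9/m$. So as $m\to\infty$, the left side of \eqref{char} tends to $e^{2\tau\zeta-\zeta^2}$ and the right side tends to $3$, locally uniformly in $(\tau,\zeta)\in\mathbb C^2$.

At $\tau_0=\pi/\sqrt{\ln3}$, the limit equation $e^{2\tau\zeta-\zeta^2}=3$ has the simple root $\zeta_0=i\sqrt{\ln3}$. Its continuation $\zeta(\tau)$ satisfies
$$
\operatorname{Re}\zeta'(\tau_0)=\operatorname{Re}\frac{\zeta_0}{\zeta_0-\tau_0}=\frac{\ln3}{\tau_0^2+\ln3}>0 .
$$
By Hurwitz's theorem and the implicit function theorem, for large $m$ equation \eqref{char} has a simple root $\zeta_m(\tau)$, holomorphic near $\tau_0$, which converges to $\zeta(\tau)$ together with its derivative. Hence there are real numbers $\tau_m\to\tau_0$ with
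$$
\operatorname{Re}\zeta_m(\tau_m)=0,\qquad\operatorname{Im}\zeta_m(\tau_m)>0,\qquad\operatorname{Re}\zeta_m'(\tau_m)>0 .
$$
The corresponding $a$ lies in $(-m,0)$, because $1/\sqrt S\le3\sqrt m$.

For $\lambda=i\xi$, the numerator in \eqref{char} has modulus $\prod_j|\beta+2j-i\xi|\,|\gamma+2j+i\xi|$, which is strictly increasing in $|\xi|$. So the pair just found are the only eigenvalues on the imaginary axis. They are simple, and they cross the axis with nonzero speed. Under these conditions the Hopf bifurcation theorem \cite{MM} gives nonconstant periodic solutions arbitrarily close to the equilibrium, for parameter values arbitrarily close to $\tau_m$. These solutions are positive, and $p\in(2,3)$.
\hfill$\square$

\end{document}
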